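\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\SP}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

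\begin{document}

\title[BSDEs in general filtration with continuous drivers]{Nonlinear BSDEs in general filtration with continuous drivers: a Peano theorem and the sharp Osgood condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study multidimensional backward stochastic differential equations (BSDEs) on a general filtered space, with a driver that depends on the whole martingale part of the solution. We prove that a solution exists, for every maturity and for data in $L^p$, $p>1$, whenever the driver is continuous, is local in $\omega$ and obeys growth bounds. In particular, every multidimensional non-Markovian Brownian BSDE with a continuous generator of linear growth has a strong solution. For drivers that need not be local, such as mean-field ones, we find all moduli of continuity $\kappa$ that can replace the Lipschitz condition in the theorem of Klimsiak and Rzymowski. Existence and uniqueness hold if $\int_0^1x\,\kappa(x)^{-2}\,dx=\infty$, and each of them can fail otherwise.
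\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,\FF,P)$ be a probability space with a filtration $\mathbb F=(\FF_t)$ satisfying the usual conditions. Fix $T>0$, $p\in(1,\infty)$ and an $\FF_T$-measurable random vector $\xi\in L^p$. We are concerned with the backward stochastic differential equation (BSDE)
\begin{equation}\label{bsde}
Y_t=\xi+\int_t^Tf(r,Y_r,M)\,dr-\int_t^TdM_r,\quad t\in[0,T].
\end{equation}
The unknowns are an adapted c\`adl\`ag process $Y$ and a martingale $M$, both with values in $\R^l$, and the driver $f$ takes the whole process $M$ as an argument. When $\mathbb F$ is generated by a Brownian motion $B$, this includes the equation
\begin{equation}\label{classical}
Y_t=\xi+\int_t^Tg(r,Y_r,Z_r)\,dr-\int_t^TZ_r\,dB_r,\quad t\in[0,T],
\end{equation}
of Pardoux and Peng \cite{PP}.

Equations of the form \eqref{bsde} go back to Liang, Lyons and Qian \cite{LLQ} and were developed further by Cheridito and Nam \cite{CN}. Klimsiak and Rzymowski \cite[Theorem 6.3]{KR} solved them for $p=2$ and arbitrary $T$. They assumed that $f$ is continuous and monotone in $y$, and Lipschitz in $M$ in the sense that, for all $t$,
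\begin{equation}\label{lip}
E\int_t^T|f(r,Y_r,M)-f(r,Y_r,M')|^2\,dr\le\lambda E\int_t^Td[M-M']_r .
\end{equation}
Our aim is to determine how much of this regularity is needed.

For $l\ge2$ the question has remained unsettled even for \eqref{classical}. If $l=1$, continuity and linear growth of $g$ suffice for existence, by a result of Lepeltier and San Mart\'in \cite{LSM} that rests on comparison. For systems, the known results need more. Hamad\`ene, Lepeltier and Peng \cite{HLP} treat Markovian data under a condition on the laws of the forward process; see \cite{HSW} for a recent infinite-horizon version. Hamad\`ene \cite{H} and Fan, Jiang and Davison \cite{FJD} treat uniformly continuous generators whose $i$th component depends on $z$ only through its $i$th row. Bahlali \cite{Ba} and Bahlali, Essaky and Hassani \cite{BEH} admit moduli in $z$ of square-root-logarithmic type, along with a slightly superlinear growth that we do not consider. The non-Lipschitz results of \cite{CN} involve a compactness assumption. Bouchemella and Raynaud de Fitte \cite{BR} obtain weak solutions, on an extended probability space, for continuous generators affine in $z$. Finally, the preprint \cite{LS} asserts existence and uniqueness, by a common method, for generators that are uniformly continuous in $z$ and have an Osgood modulus in $y$. Theorem \ref{thm:sharp}(i) below shows that its uniqueness assertion is false.

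Our main result (Theorem \ref{thm:main}) is that, for existence, both \eqref{lip} and monotonicity can be replaced by continuity and growth bounds, provided that the driver is \emph{local}. This means that on an event $A\in\FF_t$ the values of the driver after time $t$ are determined by the increments of $M$ after time $t$ on the same event. Classical drivers, drivers with jumps, and drivers that involve conditional expectations of the future of $M$ are all local. As a consequence (Corollary \ref{cor:classical}),
\begin{quote}
equation \eqref{classical} has a solution on the given probability space, in every dimension, whenever $g(\omega,t,y,z)$ is continuous and of linear growth in $(y,z)$.
\end{quote}
This is the analogue for BSDEs of Peano's theorem. To our knowledge it was open even for bounded uniformly continuous $g$.

Drivers that depend on the law of $M$ are not local, and for them continuity is not enough. We show (Theorem \ref{thm:osgood}) that \eqref{bsde} has exactly one solution, without any locality, if the linear moduli in \eqref{lip} and in the monotonicity condition are replaced by a concave modulus $\kappa$ with
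\begin{equation}\label{osgood}
\int_0^1\frac{x\,dx}{\kappa(x)^2}=\infty .
\end{equation}
The theorem of \cite{KR} is the case $p=2$, $\kappa(x)=Cx$. Conditions of this type in the variable $y$ are due to Mao \cite{Mao} (see also \cite{Fan}); the new point is the variable $M$. Condition \eqref{osgood} is optimal (Theorem \ref{thm:sharp}). For every modulus that violates it and every $p>1$, there is a scalar mean-field equation with no solution, and a two-dimensional equation \eqref{classical} with infinitely many.

The obstacle in the main result is that a bounded sequence of approximate solutions need not have a subsequence that converges in probability. We use the fact that approximate solutions can be pasted. One may follow one of them on $A\in\FF_t$ and another on the complement of $A$, and then solve backward from time $t$. We prove that pasting, together with boundedness, produces a convergent sequence (Theorem \ref{thm:compact}). The argument combines measurable choices of subsequences, familiar from arbitrage theory \cite{KS}, with Zorn's lemma and the Mittag-Leffler argument for inverse limits \cite[Ch.~II, \S3.5]{Bou}. A related device, a transfinite iteration of random compact convex sets, is used by Wang \cite{W} for quadratic systems arising in a particular two-player game.

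Section \ref{sec:prel} fixes the notation and hypotheses, and Section \ref{sec:ex} illustrates them. Section \ref{sec:apriori} introduces exact and approximate solutions and gives a priori estimates. The compactness principle is proved in Section \ref{sec:compact} and the main result in Section \ref{sec:main}. Section \ref{sec:osgood} deals with condition \eqref{osgood} and its optimality.

\section{Preliminaries}\label{sec:prel}

\subsection{Basic notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\Omega,P)$. For processes, ``a.e.''\ and ``in measure'' refer to $P\otimes dt$. Let $\SP^p$ be the space of $\R^l$-valued adapted c\`adl\`ag processes $Y$ with $\sup_t|Y_t|\in L^p$. Let $\MM^p_0$ be the space of martingales in $\SP^p$ that start at zero. We put $[M]=\sum_i[M^i]$ and $[M]_s^t=[M]_t-[M]_s$, and we set
\begin{gather*}
\|Y\|_{\SP,t}=\Big\|\sup_{t\le r\le T}|Y_r|\Big\|_p,\qquad
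\|M\|_{\MM,t}=\big\|([M]_t^T)^{1/2}\big\|_p,\\
\|H\|_{\HH,t}=\Big\|\Big(\int_t^T|H_r|^2dr\Big)^{1/2}\Big\|_p,\qquad
\|(Y,M)\|_t=\|Y\|_{\SP,t}+\|M\|_{\MM,t}.
\end{gather*}
The index $t$ is omitted when $t=0$. In any Hilbert space, $\Pi_R$ is the projection onto the closed ball of radius $R$ centred at zero. BDG stands for the Burkholder--Davis--Gundy inequality.

A \emph{modulus} is a continuous, concave, nondecreasing function $\kappa$ on $[0,\infty)$ with $\kappa(0)=0$ and $\kappa(x)>0$ for $x>0$. Then $\kappa(x)/x$ is nonincreasing, and $\kappa(x)\le\kappa(a)(1+x/a)$ for all $x\ge0$, $a>0$. Taking $a=\|H\|_{\HH,t}$ gives
\begin{equation}\label{jensen}
\|\kappa(|H|)\|_{\HH,t}\le(1+\sqrt T)\,\kappa(\|H\|_{\HH,t}).
\end{equation}

\subsection{Assumptions on the data}
Throughout, $\xi\in L^p$, and a \emph{driver} is a map
\[
f:\Omega\times[0,T]\times\R^l\times\MM_0^p\to\R^l
\]
which, for each $M$, is progressively measurable in $(\omega,t)$ and continuous in $y$. Pointwise conditions on $f$ are required a.e., with an exceptional set that may depend on the martingales involved but not on $y$.

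The main result uses the following hypotheses.
\begin{enumerate}
\item[(A1)] (Locality.) If $A\in\FF_t$ and $\one_A(M_r-M_t)=\one_A(M'_r-M'_t)$ for $r\in[t,T]$, then $f(\cdot,y,M)=f(\cdot,y,M')$ on $A\times[t,T]$ for all $y$.
\item[(A2)] (Continuity.) If $X^n\to X$ in $\SP^p$ and $M^n\to M$ in $\MM^p_0$, then $f(\cdot,X^n,M^n)\to f(\cdot,X,M)$ in measure.
\item[(A3)] There are $\lambda>0$, a progressive process $\gamma\ge0$ with $\int_0^T\gamma_r\,dr\in L^p$, and for each $M$ a progressive process $H^M\ge0$, such that for all $t,y,M$,
\begin{gather*}
\|H^M\|_{\HH,t}\le\lambda(1+\|M\|_{\MM,t}),\\
\langle y,f(t,y,M)\rangle\le(1+|y|)(\gamma_t+\lambda|y|+H^M_t).
\end{gather*}
\item[(A4)] For all $R,\eta>0$ there is a progressive process $\psi\ge0$ with $\int_0^T\psi_r\,dr<\infty$ a.s.\ such that for every $M$,
\[
\sup_{|y|\le R}|f(t,y,M)|\le\psi_t+\eta\,(H^M_t)^2 .
\]
\end{enumerate}
In Section \ref{sec:osgood} we use the following ones instead, for a given modulus $\kappa$.
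\begin{enumerate}
\item[(H1)] $\int_0^T|f(r,0,0)|\,dr\in L^p$.
\item[(H2)] $\langle y-y',f(t,y,M)-f(t,y',M)\rangle\le\kappa(|y-y'|)^2$ for all $y,y',M$.
\item[(H3)] For all $t\in[0,T]$, $X\in\SP^p$ and $M,M'\in\MM^p_0$,
\[
\|f(\cdot,X,M)-f(\cdot,X,M')\|_{\HH,t}\le\kappa(\|M-M'\|_{\MM,t}).
\]
\item[(H4)] $\int_0^T|f(r,y,0)|\,dr<\infty$ a.s.\ for each $y\in\R^l$.
\end{enumerate}

\begin{remark}
In \cite{KR} the Lipschitz condition is written for a constant $y$, but it is applied with a process in place of $y$ (see the proofs of Proposition 4.2 and Lemma 6.1 there). We state \eqref{lip} and (H3) in the form in which the condition is used. Hypothesis (H4) is weaker than the assumption of \cite{KR} that $\int_0^T\sup_{|y|\le R}|f(r,y,0)|\,dr\in L^2$ for all $R$. Lemma \ref{lem:HA} shows that (H1)--(H4) imply (A2)--(A4).
\end{remark}

\section{Examples of drivers}\label{sec:ex}

\begin{example}[Classical BSDEs]\label{ex:classical}
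Let $B$ be a $d$-dimensional $\mathbb F$-Brownian motion, and let $Z^M$ be the density of $[M,B]$ with respect to $dt$. Then $\|Z^M\|_{\HH,t}\le\|M\|_{\MM,t}$. If $B$ generates $\mathbb F$, then $M=\int_0^\cdot Z^M_r\,dB_r$. Let $g(t,y,z)$ be progressive in $(\omega,t)$ and continuous in $(y,z)$. Suppose that
\begin{equation}\label{growth}
\begin{split}
\langle y,g(t,y,z)\rangle&\le(1+|y|)(\gamma_t+\lambda|y|+\lambda|z|),\\
\sup_{|y|\le R}|g(t,y,z)|&\le\psi^R_t+c_R|z|^\alpha,\qquad R>0,
\end{split}
\end{equation}
with $\gamma,\lambda$ as in (A3), $0\le\alpha<2$, constants $c_R$, and progressive processes $\psi^R$ with integrable paths. Then $f(t,y,M)=g(t,y,Z^M_t)$ satisfies (A1)--(A4) with $H^M=\lambda|Z^M|$. For (A2), note that $M^n\to M$ implies $Z^{M^n}\to Z^M$ in measure. Both bounds in \eqref{growth} hold if $|g(t,y,z)|\le\gamma_t+\lambda(|y|+|z|)$.
\end{example}

\begin{example}[Jumps and dependence on the future]
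Let $p=2$. Let $h$ map $\MM^2_0$ to progressive processes with values in a separable Hilbert space, with $h(0)=0$ and
\[
\|h(M)-h(M')\|_{\HH,t}\le c\,\|M-M'\|_{\MM,t},\quad t\in[0,T].
\]
This is the setting of \cite{LLQ,KR}. If $h$ is local in the sense of (A1), and $g$ is continuous and satisfies \eqref{growth}, then $g(t,y,h(M)_t)$ satisfies (A1)--(A4). One may take for $h(M)$ the integrand of $M$ with respect to a compensated Poisson random measure. One may also take for $h(M)_t$ any of
\[
E(Z^M_{t+\delta}|\FF_t)\one_{\{t\le T-\delta\}},\qquad
E\Big(\sup_{t\le r\le T}|M_r-M_t|\,\Big|\,\FF_t\Big),\qquad
E([M]_t^T|\FF_t)^{1/2}.
\]
These three are local because $\one_A$, $A\in\FF_t$, can be moved inside the conditional expectation.
\end{example}

\begin{example}[Mean-field drivers]
Let $p=2$ and $f(t,y,M)=g(t,y,Z^M_t,\mathrm{Law}(Z^M_t))$. Such a driver is in general not local. Suppose that
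\[
|g(t,y,z,\mu)-g(t,y,z',\mu')|\le\kappa\big(|z-z'|+W_2(\mu,\mu')\big),
\]
where $W_2$ is the Wasserstein distance. By \eqref{jensen}, (H3) then holds with a multiple of $\kappa$. Condition \eqref{osgood} holds, for instance, if $\kappa(x)=x\sqrt{\log(1/x)\log\log(1/x)}$ near zero. It fails for $x(\log(1/x))^{\beta}$ with $\beta>1/2$.
\end{example}

\section{Solutions, approximate solutions and a priori estimates}\label{sec:apriori}

\begin{definition}
A \emph{solution} of BSDE$(\xi,f)$ is a pair $(Y,M)\in\SP^p\times\MM^p_0$ such that $\int_0^T|f(r,Y_r,M)|\,dr<\infty$ a.s.\ and \eqref{bsde} holds.
\end{definition}

The next estimates are of a standard kind (cf.\ \cite{BDHPS,KP}). We include a proof because we need (ii) in this exact form.

\begin{lemma}\label{lem:basic}
Let $(Y,M)\in\SP^p\times\MM^p_0$ satisfy $dY_t=-U_t\,dt+dM_t$, where $U$ is progressive with integrable paths. Let $a>0$ and $V=(a^2+|Y|^2)^{1/2}$. Suppose that $\langle Y,U\rangle\le V\phi$ a.e.\ for a progressive process $\phi\ge0$. Then the following hold, with $C\ge1$ depending only on $p$.
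\begin{enumerate}
\item[(i)] $V_s\le E\big(V_t+\int_s^t\phi_r\,dr\,\big|\,\FF_s\big)$ for $s\le t$.
\item[(ii)] Let $\sigma\le\tau\le T$ be stopping times. Put $V^*=\one_{\{\sigma<\tau\}}\sup_{\sigma\le r\le\tau}V_r$ and $\Phi=\int_\sigma^\tau\phi_r\,dr$. Then
\[
\big\|([M]_\sigma^\tau)^{1/2}\big\|_p^2\le C\|V^*\|_p\big(\|V^*\|_p+\|\Phi\|_p\big).
\]
\item[(iii)] $\|(Y,M)\|_s\le C\big(a+\|(Y,M)\|_t+\|\int_s^t\phi_r\,dr\|_p\big)$ for $s\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v(y)=(a^2+|y|^2)^{1/2}$ is smooth and convex, with bounded gradient $y/v(y)$. It\^o's formula for $v(Y)$ therefore gives (i).

For (ii), put $Q=[M]_\sigma^\tau$. If $p\ge2$, It\^o's formula for $|Y|^2$ gives
\[
Q\le(V^*)^2+2V^*\Phi+2\Big|\int_\sigma^\tau\langle Y_{r-},dM_r\rangle\Big|.
\]
By BDG and H\"older's inequality, the $L^{p/2}$ norm of the last term is at most $C\|V^*\|_p\|Q^{1/2}\|_p$. Young's inequality now gives (ii).

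If $p<2$, then $D^2(v^p)\ge p(p-1)v^{p-2}I$. For $\sigma<r\le\tau$ we have $v\le V^*$ on the segment joining $Y_{r-}$ and $Y_r$. Hence, on $\{\sigma<\tau\}$, It\^o's formula for $v^p(Y)$ gives
\[
\tfrac{p(p-1)}2(V^*)^{p-2}Q\le(V^*)^p+p(V^*)^{p-1}\Phi-\int_\sigma^\tau\langle\nabla(v^p)(Y_{r-}),dM_r\rangle .
\]
The stochastic integral has mean zero, since $E[(V^*)^{p-1}Q^{1/2}]<\infty$. Thus
\[
E\big[\one_{\{\sigma<\tau\}}(V^*)^{p-2}Q\big]\le C\|V^*\|_p^{p-1}(\|V^*\|_p+\|\Phi\|_p).
\]
By H\"older's inequality, $\|Q^{1/2}\|_p^2$ is at most $\|V^*\|_p^{2-p}$ times the left-hand side. This proves (ii).

Part (iii) follows from (i), Doob's inequality, and (ii) with $\sigma=s$, $\tau=t$.
\end{proof}

In an approximate solution the driver is truncated and is evaluated at a pair $(X,N)$ close to $(Y,M)$. The errors are measured pathwise or conditionally, so that the bounds survive pasting.

\begin{definition}\label{def:eps}
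Let $\eps\in(0,1]$ and $s\in[0,T]$. An \emph{$\eps$-solution on $[s,T]$} is a quintuple $(Y,M,X,N,U)$, with $Y,X\in\SP^p$, $M,N\in\MM^p_0$ and $U$ progressive with integrable paths, such that on $[s,T]$:
\begin{enumerate}
\item[(a)] $Y_t=\xi+\int_t^TU_r\,dr-\int_t^TdM_r$;
\item[(b)] a.e., $U$ lies on the segment joining $0$ and $f(\cdot,X,N)$, and $U=f(\cdot,X,N)$ wherever $|f(\cdot,X,N)|\le1/\eps$;
\item[(c)] $|Y-X|\le\eps$, and $|Y-X|\,|U|\le\eps$ a.e.;
\item[(d)] $E\big(([M-N]_t^T)^p\,\big|\,\FF_t\big)\le(\eps(T-t))^p$ a.s.\ for each $t$.
\end{enumerate}
If $s=0$ we simply speak of an \emph{$\eps$-solution}.
\end{definition}

An $\eps'$-solution with $\eps'\le\eps$ is also an $\eps$-solution. By (d), every $\eps$-solution satisfies
\begin{equation}\label{MN}
\|M-N\|_{\MM}\le\sqrt{\eps T}.
\end{equation}

\begin{lemma}\label{lem:paste}
Assume \textnormal{(A1)} and let $\eps\in(0,1]$. Then $\eps$-solutions exist. Moreover, given two $\eps$-solutions with first components $Y,Y'$, a time $s$ and an event $A\in\FF_s$, there is an $\eps$-solution whose first component equals $\one_AY+\one_{A^c}Y'$ on $[s,T]$.
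\end{lemma}

\begin{proof}
We first show that an $\eps$-solution on $[s,T]$ can be turned into an $\eps$-solution on $[0,T]$ without changing $Y$ on $[s,T]$. Let $\delta=\eps^3/c$, where $c\ge1$ depends only on $p$ and is fixed below. It suffices to extend to $[s',T]$, where $s'=(s-\delta)^+$, and then to repeat this finitely many times.

On $[s,T]$ we keep $Y,X,U$ and the increments of $M,N$. Before $s'$ we set all five processes equal to zero. Let $L_t=E(Y_s|\FF_t)$. Put $X=L$ on $[s',s)$, and let $N$ have the increments of $L$ on $[s',s]$. By (A1) with $A=\Omega$, this does not change $f(\cdot,X,N)$ on $[s,T]$. Next define
\[
U_t=\Pi_{1/\eps}f(t,X_t,N),\qquad
K_t=E\Big(\int_{s'}^sU_r\,dr\,\Big|\,\FF_t\Big),\qquad
Y_t=L_t+K_t-\int_{s'}^tU_r\,dr,
\]
where the first and third formulas are used for $t\in[s',s)$. Let $M$ have the increments of $L+K$ on $[s',s]$. Then (a) and (b) hold on $[s',T]$.

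For $t\in[s',s)$ we have $|Y_t-X_t|=|E(\int_t^sU_r\,dr|\FF_t)|\le\delta/\eps\le\eps^2$, which gives (c). Also $|K_s-K_t|\le2(s-t)/\eps$. By the conditional forms of Doob's inequality and BDG, for a suitable $c$,
\[
E\big(([K]_t^s)^p\,\big|\,\FF_t\big)^{1/p}\le c\,(s-t)^2\eps^{-2}\le\eps(s-t).
\]
Since $[M-N]_t^T=[K]_t^s+[M-N]_s^T$, the conditional Minkowski inequality gives (d). This completes the extension.

Existence follows by extending the trivial $\eps$-solution on $[T,T]$, namely $Y=X=\xi\one_{\{T\}}$, $M=N=U=0$. For the second assertion, take on $[s,T]$ the processes $Y,X,U$ and the increments of $M,N$ from the first $\eps$-solution on $A$, and from the second on $A^c$. Set everything equal to zero before $s$. Conditions (a), (c) and (d) hold on $[s,T]$ because $A\in\FF_s$, and (b) holds by (A1). It remains to extend this quintuple to $[0,T]$.
\end{proof}

\begin{proposition}\label{prop:bound}
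Assume \textnormal{(A3)}. There is a constant $C$ such that every $1$-solution satisfies
\begin{equation}\label{phi}
\langle Y,U\rangle\le(1+|Y|^2)^{1/2}(3\gamma+\hat H),\quad\text{where }\ \hat H=1+3\lambda(1+|Y|)+3H^N,
\end{equation}
and $\|(Y,M)\|+\|\hat H\|_{\HH}\le C$.
\end{proposition}

\begin{proof}
By (b), (c) and (A3),
\[
\langle Y,U\rangle\le1+\langle X,U\rangle\le1+(1+|X|)(\gamma+\lambda|X|+H^N).
\]
Since $|X|\le1+|Y|$, this gives \eqref{phi}. Put $u(t)=\|(Y,M)\|_t$. By (A3) and \eqref{MN}, $\|\hat H\|_{\HH,s}\le C(1+u(s))$. Lemma \ref{lem:basic}(iii) with $a=1$ and the Cauchy--Schwarz inequality yield
\begin{equation}\label{rec}
u(s)\le C(1+u(t))+C\sqrt{t-s}\,u(s),\quad s\le t,
\end{equation}
with $C$ depending only on the data. As $u$ is finite, $u(s)\le2C(1+u(t))$ whenever $t-s\le(2C)^{-2}$. Starting from $u(T)=\|\xi\|_p$, finitely many such steps bound $u(0)$.
\end{proof}

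\section{Compactness of families closed under pasting}\label{sec:compact}

Let $D\subset[0,T]$ be countable, and let $\cA$ be a set of $\R^l$-valued adapted processes indexed by $D$. We call $\cA$ \emph{stable} if for all $Y,Y'\in\cA$, $s\in D$ and $A\in\FF_s$ there is $Y''\in\cA$ such that
\[
Y''_t=\one_AY_t+\one_{A^c}Y'_t\quad\text{for all }t\in D,\ t\ge s .
\]
Nothing is required of $Y''$ before time $s$.

\begin{theorem}\label{thm:compact}
Let $\cA_1\supset\cA_2\supset\cdots$ be nonempty stable sets. Suppose that $\{Y_t:Y\in\cA_1\}$ is bounded in probability for each $t\in D$. Then there are $Y^n\in\cA_n$, $n\ge1$, such that $(Y^n_t)_{n\ge1}$ converges in probability for every $t\in D$.
\end{theorem}

By stability, the family $\{|Y_t|:Y\in\cA_1\}$ is closed under maxima. Therefore
\begin{equation}\label{Xi}
\Xi_t=\operatorname*{ess\,sup}_{Y\in\cA_1}|Y_t|
\end{equation}
is the a.s.\ limit of an increasing sequence from this family. It follows that $\Xi_t<\infty$ a.s., and that $\Xi_t\in L^p$ if the family is bounded in $L^p$.

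It is convenient to treat the coordinates one at a time. Order $I=D\times\{1,\dots,l\}$ lexicographically. For $i=(t,j)\in I$ put $\GG_i=\FF_t$ and $\Xi_i=\Xi_t$, and let $Y_i$ be the $j$th coordinate of $Y_t$. For a finite set $S\subset I$, let $\mathbb L(S)$ be the set of tuples $(Y_i)_{i\in S}$ of real random variables such that $Y_i$ is $\GG_i$-measurable and $|Y_i|\le\Xi_i$. We give it the metric
\[
d_S(Y,Y')=\max_{i\in S}E(|Y_i-Y'_i|\wedge1).
\]
For $\cC\subset\mathbb L(S)$, let $\cC_{\ge i}$ be the set of restrictions of its elements to the indices $\ge i$. We call $\cC$ stable if, for each $i\in S$, the set $\cC_{\ge i}$ is \emph{$\GG_i$-decomposable}, that is,
\[
Y,Y'\in\cC_{\ge i},\ A\in\GG_i\quad\Longrightarrow\quad\one_AY+\one_{A^c}Y'\in\cC_{\ge i}.
\]
The restrictions $\cA_n|_S$ are stable, and the restriction of a stable set to a smaller index set is stable.

\begin{lemma}\label{lem:chain}
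Let $S$ be finite. Let $(\cC^\alpha)$ be a nonempty family of nonempty stable subsets of $\mathbb L(S)$, totally ordered by inclusion. Then $\cC=\bigcap_\alpha\overline{\cC^\alpha}$ is nonempty and stable.
\end{lemma}

\begin{proof}
Write $S=\{i_1<\dots<i_m\}$. Let $\cE^\alpha_k$ be the closure of $\cC^\alpha_{\ge i_k}$, which is again $\GG_{i_k}$-decomposable. Let $\cE^\alpha_{m+1}$ consist of the empty tuple. We claim that for $1\le k\le m$,
\begin{equation}\label{extend}
X\in\bigcap_\alpha\cE^\alpha_{k+1}\quad\Longrightarrow\quad(V,X)\in\bigcap_\alpha\cE^\alpha_k\ \text{ for some }V .
\end{equation}
Fix such an $X$ and put $\cV^\alpha=\{V:(V,X)\in\cE^\alpha_k\}$.

First we show that $\cV^\alpha\ne\emptyset$. Choose $(V^n,X^n)\in\cC^\alpha_{\ge i_k}$ with $X^n\to X$ a.s. The variable $\bar V=\limsup_nV^n$ is finite, because $|V^n|\le\Xi_{i_k}$. Choose $n'\ge n$ so large that $\max_{n\le j\le n'}V^j\to\bar V$ in probability as $n\to\infty$. Let $\nu_n\in\{n,\dots,n'\}$ be the first index at which this maximum is attained. It is $\GG_{i_k}$-measurable and takes finitely many values, so $(V^{\nu_n},X^{\nu_n})\in\cC^\alpha_{\ge i_k}$. Since $\nu_n\ge n$, we still have $X^{\nu_n}\to X$ a.s. Hence $\bar V\in\cV^\alpha$.

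The set $\cV^\alpha$ is closed and dominated by $\Xi_{i_k}$. It is also closed under maxima, because pasting $(V,X)$ with $(V',X)$ does not change $X$. Thus it contains its essential supremum $V^\alpha$. Clearly $V^\alpha\le V^\beta$ if $\cC^\alpha\subset\cC^\beta$. Put $V=\operatorname*{ess\,inf}_\alpha V^\alpha$. For any fixed $\beta$, $V$ is also the essential infimum of the totally ordered family
\[
\{V^\alpha:\cC^\alpha\subset\cC^\beta\}\subset\cV^\beta .
\]
It is therefore the a.s.\ limit of a sequence in $\cV^\beta$, and so $V\in\cV^\beta$. This proves \eqref{extend}.

Applying \eqref{extend} for $k=m,m-1,\dots,1$ shows that $\cC\neq\emptyset$. It also shows that every element of $\bigcap_\alpha\cE^\alpha_k$ extends to an element of $\cC$. The opposite inclusion being obvious, $\cC_{\ge i_k}=\bigcap_\alpha\cE^\alpha_k$, and this set is $\GG_{i_k}$-decomposable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
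Choose nonempty finite sets $S_1\subset S_2\subset\cdots$ with union $I$. Call a sequence $(\cZ_n)_{n\ge1}$ a \emph{tower} if each $\cZ_n$ is a nonempty closed stable subset of $\mathbb L(S_n)$ and
\[
\cZ_n\subset\overline{\cA_n|_{S_n}},\qquad\cZ_{n+1}|_{S_n}\subset\cZ_n .
\]
By Lemma \ref{lem:chain}, applied to a single set, the closure of a nonempty stable set is stable. So $(\overline{\cA_n|_{S_n}})_n$ is a tower. Order towers by termwise inclusion. By Lemma \ref{lem:chain} again, the termwise intersection of a chain of towers is a tower. Zorn's lemma provides a minimal tower $(\cZ_n)$.

Put $\cZ'_n=\overline{\cZ_{n+1}|_{S_n}}$. This is a nonempty closed stable subset of $\cZ_n$, and
\[
\cZ'_{n+1}|_{S_n}\subset\cZ_{n+1}|_{S_n}\subset\cZ'_n .
\]
Thus $(\cZ'_n)$ is a tower, and by minimality $\cZ'_n=\cZ_n$. In other words, $\cZ_{n+1}|_{S_n}$ is dense in $\cZ_n$ for every $n$.

We can now choose successively $W^n\in\cZ_n$ with $d_{S_n}(W^{n+1},W^n)\le2^{-n}$. For each $i\in I$ the sequence $(W^n_i)$, defined for large $n$, is Cauchy in probability. Finally, choose $Y^n\in\cA_n$ with $d_{S_n}(Y^n,W^n)\le2^{-n}$.
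\end{proof}

\section{Proof of the main result}\label{sec:main}

\begin{theorem}\label{thm:main}
Under \textnormal{(A1)--(A4)}, \textnormal{BSDE}$(\xi,f)$ has a solution.
\end{theorem}

\begin{proof}
Let $D=\{iT2^{-k}:k\ge0,\ 0\le i\le2^k\}$. Let $\cA_n$ be the set of first components of $(1/n)$-solutions, restricted to $D$. These sets decrease, and they are nonempty and stable by Lemma \ref{lem:paste}. By Proposition \ref{prop:bound}, the variables $\Xi_t$ in \eqref{Xi} belong to $L^p$. Theorem \ref{thm:compact} and dominated convergence therefore give $(1/n)$-solutions $(Y^n,M^n,X^n,N^n,U^n)$ such that
\begin{equation}\label{conv}
(Y^n_t)_{n\ge1}\ \text{ converges in $L^p$ for every }t\in D .
\end{equation}
We show that $(Y^n,M^n)$ converges to a solution. Below, $t_i=iT2^{-k}$, where $k$ will tend to infinity, $\hat H^n$ is the process from \eqref{phi}, and $C$ does not depend on $n,m,k,R$.

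\medskip\noindent\textbf{Step 1.} \emph{The variables $\sup_t|Y^n_t|^p$ are uniformly integrable.}
Put
\[
\zeta_k=1+\max_i\Xi_{t_i}+3\int_0^T\gamma_r\,dr,\qquad\chi_n=\Big(\int_0^T(\hat H^n_r)^2dr\Big)^{1/2}.
\]
Lemma \ref{lem:basic}(i), applied on each interval $[t_i,t_{i+1}]$, and \eqref{phi} give
\[
\sup_t|Y^n_t|\le\sup_tE(\zeta_k|\FF_t)+\sqrt{T2^{-k}}\,\sup_tE(\chi_n|\FF_t).
\]
The first term is in $L^p$ and does not depend on $n$. The second has $L^p$ norm at most $C2^{-k/2}$. Since $k$ is arbitrary, the claim follows.

\medskip\noindent\textbf{Step 2.} \emph{Control of the drifts.}
Let $\eta>0$. By Proposition \ref{prop:bound} there is $\rho>0$ such that, for every $n$, with probability at least $1-\eta$,
\[
\sup_t|X^n_t|\le\rho\quad\text{and}\quad\int_0^T(H^{N^n}_r)^2dr\le\rho .
\]
Take $\psi$ from (A4) for the parameters $\rho$ and $\eta/\rho$. Since $|U^n|\le|f(\cdot,X^n,N^n)|$, we get
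\begin{equation}\label{ui}
\sup_nP\Big(\int_0^T(|U^n_r|-\psi_r)^+dr>\eta\Big)\le\eta .
\end{equation}
Put $\Lambda^n_t=\int_0^t|U^n_r|\,dr$ and $o^n_k=\max_i(\Lambda^n_{t_{i+1}}-\Lambda^n_{t_i})$. As $\eta$ is arbitrary and $\psi$ has integrable paths, \eqref{ui} has two consequences. The sequence $(\Lambda^n_T)$ is bounded in probability, and $o^n_k\to0$ in probability as $k\to\infty$, uniformly in $n$.

\medskip\noindent\textbf{Step 3.} \emph{$(Y^n)$ is Cauchy in $\SP^p$.}
For $n,m\ge1$ and $R>0$ put
\[
\tau=\inf\{t:\Lambda^n_t+\Lambda^m_t\ge R\}\wedge T,\qquad G=\{\tau<T\}.
\]
By Step 2, $P(G)\to0$ as $R\to\infty$, uniformly in $n,m$. Hence, by Step 1,
\[
e(R):=\sup_{n,m,j}\Big\|\one_G\big(1+\sup_t|Y^j_t|\big)\Big\|_p\to0\quad\text{as }R\to\infty .
\]
Write $\bar Y=Y^n-Y^m$, and define $\bar M$ and $\bar U$ likewise. For $t\in[t_i,t_{i+1}]$,
\[
\bar Y_{t\wedge\tau}=E\Big(\bar Y_{t_{i+1}\wedge\tau}+\int_{t\wedge\tau}^{t_{i+1}\wedge\tau}\bar U_r\,dr\,\Big|\,\FF_t\Big).
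\]
The variable under the conditional expectation has modulus at most
\[
\max_i|\bar Y_{t_i}|+\one_G\sup_r|\bar Y_r|+R\wedge(o^n_k+o^m_k).
\]
Moreover, $\sup_t|\bar Y_t|\le\sup_t|\bar Y_{t\wedge\tau}|+\one_G\sup_t|\bar Y_t|$. Doob's inequality thus gives
\[
\|\bar Y\|_{\SP}\le C\Big(\big\|\max_i|\bar Y_{t_i}|\big\|_p+e(R)+\big\|R\wedge(o^n_k+o^m_k)\big\|_p\Big).
\]
Let $n,m\to\infty$, using \eqref{conv}. Then let $k\to\infty$, using Step 2, and finally let $R\to\infty$.

\medskip\noindent\textbf{Step 4.} \emph{$(M^n)$ is Cauchy in $\MM^p_0$.}
Apply Lemma \ref{lem:basic}(ii) to $(\bar Y,\bar M)$ between $0$ and $\tau$, with $\phi=|\bar U|$, and let $a\downarrow0$. This gives
\[
\big\|[\bar M]_\tau^{1/2}\big\|_p^2\le C\|\bar Y\|_{\SP}\big(\|\bar Y\|_{\SP}+R\big).
\]
For $j\in\{n,m\}$, apply it to $(Y^j,M^j)$ between $\tau$ and $T$, with $a=1$ and $\phi=3\gamma+\hat H^j$. Now $\|V^*\|_p\le e(R)$, so by Proposition \ref{prop:bound},
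\[
\big\|([M^j]_\tau^T)^{1/2}\big\|_p^2\le Ce(R).
\]
By Step 3, $\limsup_{n,m\to\infty}\|M^n-M^m\|_{\MM}\le C\sqrt{e(R)}$, and $R$ is arbitrary.

\medskip\noindent\textbf{Step 5.} \emph{Passage to the limit.}
Let $(Y,M)$ be the limit of $(Y^n,M^n)$, and put $U=f(\cdot,Y,M)$. By (A4), $U$ has integrable paths. By Definition \ref{def:eps}(c) and \eqref{MN}, $X^n\to Y$ in $\SP^p$ and $N^n\to M$ in $\MM^p_0$. By (A2) and Definition \ref{def:eps}(b), $U^n\to U$ in measure. With $\psi$ as in \eqref{ui},
\[
|U^n-U|\le|U^n-U|\wedge(\psi+|U|)+(|U^n|-\psi)^+ .
\]
The time integral of the first term on the right tends to zero in probability, by dominated convergence along a.e.\ convergent subsequences. The second term is controlled by \eqref{ui}, where $\eta$ is arbitrary. Hence $\int_0^T|U^n_r-U_r|\,dr\to0$ in probability. Letting $n\to\infty$ in Definition \ref{def:eps}(a) gives \eqref{bsde}.
\end{proof}

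By Example \ref{ex:classical} we obtain the following.

\begin{corollary}\label{cor:classical}
Let $\mathbb F$ be the augmented filtration of a $d$-dimensional Brownian motion, and let $\xi\in L^p$, $p>1$. Let $g:\Omega\times[0,T]\times\R^l\times\R^{l\times d}\to\R^l$ be progressive in $(\omega,t)$ and continuous in $(y,z)$. Suppose that
\[
|g(t,y,z)|\le\gamma_t+\lambda(|y|+|z|),\qquad\int_0^T\gamma_r\,dr\in L^p,
\]
or, more generally, that \eqref{growth} holds. Then \eqref{classical} has an $\mathbb F$-progressive solution $(Y,Z)$ with $\|Y\|_{\SP}+\|Z\|_{\HH}<\infty$.
\end{corollary}

\section{Osgood type condition on the driver}\label{sec:osgood}

\subsection{Existence and uniqueness}
In this section the driver is not assumed to be local.

\begin{lemma}\label{lem:HA}
For any modulus $\kappa$, \textnormal{(H1)--(H4)} imply \textnormal{(A2)--(A4)}.
\end{lemma}

\begin{proof}
Condition (A2) follows from (H3) and the continuity of $f$ in $y$.

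A bounded progressive process $X$ is the a.e.\ limit of the bounded continuous processes $n\int_{(t-1/n)^+}^tX_r\,dr$. By Fatou's lemma, (H3) extends to such $X$. Put
\[
H^M_t=\sup_{y\in\mathbb Q^l}|f(t,y,M)-f(t,y,0)| .
\]
A maximum over finitely many $y$ is attained along a bounded progressive process. By monotone convergence,
\[
\|H^M\|_{\HH,t}\le\kappa(\|M\|_{\MM,t})\le\kappa(1)(1+\|M\|_{\MM,t}).
\]
By (H2),
\[
\langle y,f(t,y,M)\rangle\le|y|H^M_t+|y|\,|f(t,0,0)|+\kappa(1)^2(1+|y|)^2 .
\]
Together with (H1), this gives (A3).

For (A4), let $|y|\le R$. Let $q$ be a vertex of the cube $[-R-1,R+1]^l$ whose coordinates have signs opposite to those of $f(t,y,0)$. With $\rho=R+(R+1)\sqrt l$, (H2) gives
\[
|f(t,y,0)|\le\langle y-q,f(t,y,0)\rangle\le\rho\,|f(t,q,0)|+\kappa(\rho)^2 .
\]
There are finitely many vertices, so $\sup_{|y|\le R}|f(\cdot,y,0)|$ has integrable paths by (H4). It remains to use $H^M\le1/(4\eta)+\eta(H^M)^2$.
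\end{proof}

\begin{lemma}\label{lem:gronwall}
Assume \eqref{osgood} and let $C\ge1$. Let $u:[0,T]\to[0,\infty)$ satisfy $u(T)=0$ and, for all $s\le t$ and $a>0$,
\[
u(s)\le C\Big(a+u(t)+(t-s)\frac{\kappa(a)^2}{a^2}\,(a+u(s))+\sqrt{t-s}\,\kappa(u(s))\Big).
\]
Then $u(0)=0$.
\end{lemma}

\begin{proof}
The function $\delta(x)=(x/(9C\kappa(x)))^2$ is nondecreasing. Suppose that $u(s)>0$. Put $a=u(s)/(4C)$ and let $0\le t-s\le\delta(a)$. Then $\beta:=\sqrt{t-s}\,\kappa(a)/a\le1/(9C)$ and $\kappa(u(s))\le4C\kappa(a)$. Dividing the assumed inequality by $C$ gives
\[
4a\le a+u(t)+5C\beta^2a+4C\beta a\le2a+u(t).
\]
Hence $u(t)\ge u(s)/(2C)$.

Suppose now that $u(0)>0$. Put $x_j=(2C)^{-j}u(0)/(4C)$, $s_0=0$ and $s_{j+1}=T\wedge(s_j+\delta(x_j))$. By induction, $u(s_j)\ge4Cx_j>0$. On the other hand, by \eqref{osgood},
\[
\log(2C)\sum_{j\ge0}\delta(x_j)\ge\int_0^{x_0}\frac{\delta(x)}x\,dx=\infty .
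\]
So $s_j=T$ for some $j$, which contradicts $u(T)=0$.
\end{proof}

\begin{theorem}\label{thm:osgood}
Assume \textnormal{(H1)--(H4)} with a modulus $\kappa$ satisfying \eqref{osgood}. Then \textnormal{BSDE}$(\xi,f)$ has exactly one solution.
\end{theorem}

\begin{proof}
For fixed $N\in\MM^p_0$, the driver $f^N(t,y)=f(t,y,N)$ satisfies (H1)--(H4), and it is trivially local. By Lemma \ref{lem:HA} and Theorem \ref{thm:main}, BSDE$(\xi,f^N)$ has a solution.

Let $(Y,M)$ and $(Y',M')$ be solutions for $f^N$ and $f^{N'}$, and put $u(t)=\|(Y-Y',M-M')\|_t$. Let $a>0$ and $V=(a^2+|Y-Y'|^2)^{1/2}$. Since $V\ge a$, we have $\kappa(|Y-Y'|)\le V\kappa(a)/a$. By (H2), Lemma \ref{lem:basic} applies to the difference of the two solutions with
\[
\phi=\frac{\kappa(a)^2}{a^2}\,V+|f(\cdot,Y',N)-f(\cdot,Y',N')| .
\]
Part (iii) of that lemma and (H3) give, for $s\le t$,
\begin{equation}\label{stab}
u(s)\le C\Big(a+u(t)+(t-s)\frac{\kappa(a)^2}{a^2}\,(a+u(s))+\sqrt{t-s}\,\kappa(\|N-N'\|_{\MM,s})\Big).
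\end{equation}
For two solutions of BSDE$(\xi,f)$ we may take $N=M$ and $N'=M'$. Lemma \ref{lem:gronwall} then proves uniqueness.

For existence, put $M^0=0$ and let $(Y^n,M^n)$ solve BSDE$(\xi,f^{M^{n-1}})$. Set
\[
u_k(t)=\max_{1\le n\le k}\|(Y^n-Y^1,M^n-M^1)\|_t .
\]
For $n\le k$ we have $\|M^{n-1}\|_{\MM,s}\le u_k(s)+\|M^1\|_{\MM}$. By \eqref{stab} with $a=1$, $N=M^{n-1}$ and $N'=0$, the function $u_k$ satisfies \eqref{rec} with a constant independent of $k$. So the sequence $(Y^n,M^n)$ is bounded, and
\[
u(t)=\limsup_{n,m\to\infty}\|(Y^n-Y^m,M^n-M^m)\|_t
\]
is finite. Taking upper limits in \eqref{stab} shows that $u$ satisfies the hypothesis of Lemma \ref{lem:gronwall}. Hence $(Y^n,M^n)$ converges in $\SP^p\times\MM^p_0$ to a pair $(Y,M)$.

By (H3), $\|f(\cdot,Y^n,M^{n-1})-f(\cdot,Y^n,M)\|_{\HH}\to0$. Along a subsequence, $Y^n\to Y$ uniformly a.s. Along it, by (A4) and dominated convergence,
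\[
\int_0^T|f(r,Y^n_r,M)-f(r,Y_r,M)|\,dr\to0\quad\text{a.s.}
\]
Thus $(Y,M)$ solves BSDE$(\xi,f)$.
\end{proof}

\subsection{Optimality}
The example in part (ii) below is modelled on Yorke's differential equation without solutions in a Hilbert space \cite{Yo}. For ordinary differential equations in Banach spaces, the necessity of Osgood's condition for existence is due to Shkarin \cite{Sh}.

\begin{theorem}\label{thm:sharp}
Let $T>0$ and $p>1$, and let $\kappa$ be a modulus for which \eqref{osgood} fails. Let $\mathbb F$ be the augmented filtration of a one-dimensional Brownian motion $B$.
\begin{enumerate}
\item[(i)] There is a bounded function $g:\R^2\to\R^2$ with $|g(z)-g(z')|\le\kappa(|z-z'|)$ such that $f(t,y,M)=g(Z^M_t)$ satisfies \textnormal{(A1)} and \textnormal{(H1)--(H4)}, and \textnormal{BSDE}$(0,f)$ has uncountably many solutions.
\item[(ii)] For $l=1$ there is a driver $f$, independent of $y$, that satisfies \textnormal{(H1)--(H4)} and for which \textnormal{BSDE}$(0,f)$ has no solution. At time $t$ it depends on $M$ only through the joint law of $Z^M_t$ and $B$.
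\end{enumerate}
\end{theorem}

\begin{proof}
Put $k(x)=c\,\kappa(x\wedge1)$, where $c>0$ will be taken small in terms of $p$ and $T$. The function $\alpha(x)=k(x)/x$ is continuous and nonincreasing. Hence $b(x)=x/\alpha(x)=x^2/k(x)$ is an increasing, locally Lipschitz homeomorphism of $(0,\infty)$, and $(\log b)'(x)\le2/x$. Define
\[
\Gamma(\rho)=\int_0^\rho\frac{dx}{x\,\alpha(b^{-1}(x))^2}.
\]
Substitution gives $\Gamma(b(v))\le2\int_0^vx\,k(x)^{-2}dx$, which is finite because \eqref{osgood} fails. Also $\Gamma(\infty)=\infty$, so $\Gamma$ is a $C^1$ diffeomorphism of $(0,\infty)$. For $t\in[0,T)$ put
\[
\varrho(t)=\Gamma^{-1}\big((T-t)/2\big),\qquad v(t)=b^{-1}(\varrho(t)),\qquad a(t)=\alpha(v(t)).
\]
These functions are continuous and positive, $v$ is bounded, and
\begin{equation}\label{rho}
\varrho'=-\tfrac12a^2\varrho,\qquad\varrho(T-)=0,\qquad v=a\varrho,\qquad k(v)=a^2\varrho .
\end{equation}

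\medskip\noindent\emph{Proof of} (i).
Identify $\R^2$ with $\mathbb C$ and put $g(z)=-i\alpha(|z|)z$, $g(0)=0$. For $|z|\ge|z'|>0$,
\[
\big(\alpha(|z'|)-\alpha(|z|)\big)|z'|\le k(|z|)-\alpha(|z|)|z'|\le\alpha(|z|)\,|z-z'| .
\]
Since $|z|\ge|z-z'|/2$, it follows that
\[
|g(z)-g(z')|\le2\alpha(|z|)\,|z-z'|\le4k(|z-z'|),
\]
and the last bound is obvious if $z'=0$. For $c\le1/(4+4\sqrt T)$, \eqref{jensen} gives (H3). The other hypotheses are immediate.

For $\vartheta\in[0,2\pi)$ and $t<T$ put
\[
Y_t=\varrho(t)\exp\Big(i\vartheta+i\int_0^ta(r)\,dB_r\Big),\qquad Z_t=ia(t)Y_t,
\]
and let $Y_T=0$. Both processes are bounded, and $Y$ is continuous on $[0,T]$. By \eqref{rho}, $|Z_t|=v(t)$, so $g(Z_t)=a(t)^2Y_t$. It\^o's formula gives
\[
dY_t=-a(t)^2Y_t\,dt+Z_t\,dB_t=-g(Z_t)\,dt+Z_t\,dB_t .
\]
Thus each $\vartheta$ yields a different solution.

\medskip\noindent\emph{Proof of} (ii).
Let $\mathbb H=L^2(0,T/2)$, with norm $|\cdot|$, and let $W(h)=\int_0^{T/2}h\,dB$ for $h\in\mathbb H$. For a measurable deterministic function $r\mapsto h_r\in\mathbb H$ we use a jointly measurable version of $W(h_r)$. Minkowski's inequality and the equivalence of Gaussian moments give, for $1\le q<\infty$,
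\begin{equation}\label{gauss}
\Big\|\Big(\int_t^TW(h_r)^2dr\Big)^{1/2}\Big\|_q\le C_q\Big(\int_t^T|h_r|^2dr\Big)^{1/2}.
\end{equation}
For $t\in[T/2,T)$ put
\[
\theta_t=\int_{T/2}^ta(r)\,dB_r,\qquad\pi(t)=\frac T2\cdot\frac{\varrho(t)^2}{\varrho(T/2)^2}.
\]
Then $\theta$ is independent of $\FF_{T/2}$ and $E\cos^2\theta_t\ge1/2$. Also $\pi'=-a^2\pi$, and $\pi$ decreases from $T/2$ to $0$.

Let $M\in\MM^p_0$. For a.e.\ $t\in[T/2,T)$ we have $Z^M_t\in L^{p\wedge2}$, and we define $z^M_t\in\mathbb H$ by
\[
\langle z^M_t,h\rangle=\frac{E\big(Z^M_tW(h)\cos\theta_t\big)}{E\cos^2\theta_t},\quad h\in\mathbb H .
\]
For all other $t$ put $z^M_t=0$. By H\"older's inequality and \eqref{gauss} with $q=p/(p-1)$,
\[
\int_t^T\langle z^M_r,h_r\rangle\,dr\le2C_q\|M\|_{\MM,t}\Big(\int_t^T|h_r|^2dr\Big)^{1/2}
\]
for all bounded measurable $(h_r)$. Hence $\|z^M\|_{\HH,t}\le2C_q\|M\|_{\MM,t}$.

For $s\in(0,T/2]$ and $w\in\mathbb H$ define
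\[
G(s,w)=\one_{(0,s)}\big(\Pi_1w+(1-|w|)^+s^{-1/2}\big)\in\mathbb H .
\]
Then $|G|\le1$ and $|G(s,w)-G(s,w')|\le2(|w-w'|\wedge1)$. Our driver is
\[
f(t,M)=k(v(t))\,W(G^M_t)\sin\theta_t,\qquad G^M_t=G\big(\pi(t),z^M_t/v(t)\big),
\]
for $t\in[T/2,T)$, and $f=0$ at other times. With $x=|z^M_t-z^{M'}_t|$ we have
\[
k(v(t))\,|G^M_t-G^{M'}_t|\le2\alpha(v(t))\,(x\wedge v(t))\le2k(x).
\]
By \eqref{gauss}, \eqref{jensen} and the linearity of $M\mapsto z^M$,
\[
\|f(\cdot,M)-f(\cdot,M')\|_{\HH,t}\le C\,k(\|M-M'\|_{\MM,t}),
\]
with $C$ depending only on $p$ and $T$. So (H3) holds for $c\le1/C$. Since $k$ is bounded, \eqref{gauss} gives $\|f(\cdot,M)\|_{\HH}<\infty$ for each $M$, whence (H1) and (H4). Condition (H2) is trivial.

Suppose that $(Y,M)$ solves BSDE$(0,f)$. By \eqref{rho}, for $T/2\le t\le r<T$,
\[
E(\sin\theta_r|\FF_t)=\frac{\varrho(r)}{\varrho(t)}\sin\theta_t .
\]
Therefore $Y_t=E(\int_t^Tf(r,M)\,dr|\FF_t)$ is given on $[T/2,T)$ by
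\[
Y_t=\varrho(t)\,W(w_t)\sin\theta_t,\qquad w_t=\frac1{\pi(t)}\int_t^T(-\pi'(r))\,G^M_r\,dr .
\]
The process $W(w_t)$ is $\FF_{T/2}$-measurable and locally absolutely continuous in $t$. By It\^o's formula, $Z^M_t=v(t)W(w_t)\cos\theta_t$, and so $z^M_t=v(t)w_t$ for a.e.\ $t$. In the variable $s=\pi(t)$, the continuous $\mathbb H$-valued function $w$ thus solves
\begin{equation}\label{w}
w(s)=\frac1s\int_0^sG(r,w(r))\,dr,\qquad0<s\le T/2 .
\end{equation}

We show that \eqref{w} is impossible. It implies that $|w(s)|\le1$ and that $w(s)$ vanishes outside $(0,s)$. Hence
\[
G(s,w(s))=w(s)+(1-|w(s)|)\,s^{-1/2}\one_{(0,s)},
\]
and differentiating \eqref{w} gives $w'(s)=(1-|w(s)|)\,s^{-3/2}\one_{(0,s)}$. Integrate this from $s_1$ to $s$, and use that $w(s_1)$ vanishes outside $(0,s_1)$. As $s_1>0$ is arbitrary, we find
\begin{equation}\label{w2}
w(s)(x)=\int_x^s(1-|w(r)|)\,r^{-3/2}\,dr\quad\text{for a.e. }x\in(0,s).
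\end{equation}
In particular $|w(s)|$ is nondecreasing in $s$. If $|w(s)|<1$ for some $s$, then \eqref{w2} gives
\[
w(s)(x)\ge2(1-|w(s)|)\,(x^{-1/2}-s^{-1/2}),
\]
which is not square integrable on $(0,s)$. So $|w(s)|=1$ for all $s$. But then \eqref{w2} gives $w=0$, a contradiction.
\end{proof}

\begin{remark}
By Lemma \ref{lem:HA}, the driver in (ii) satisfies (A2)--(A4). It also satisfies (A1) for $A=\Omega$. Thus locality in $\omega$ cannot be removed from Theorem \ref{thm:main}. In (i) the dimension cannot be lowered, since for $l=1$ a uniformly continuous generator $g(z)$ gives uniqueness \cite{Jia}.
\end{remark}

\end{document}
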